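\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
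\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dm}{\Delta_{\max}}

\begin{document}

\title[Spin chains and conformal field theories]{Conformal field theories as continuum limits of nearest-neighbour quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unitary two-dimensional conformal field theory with discrete spectrum and a boundary condition, in the sense of Segal's axioms with thin parts, is the continuum limit of a quantum spin chain.
The chain has a fixed finite-dimensional Hilbert space at each site and a translation invariant nearest-neighbour interaction that does not depend on its length.
Along the dyadic partitions of the circle, the low-lying spectrum, the dyadic rotations and the correlation functions converge to those of the given theory.
The proof represents the imaginary time evolution as a random stack of thin surfaces and controls it at all scales by a convergent renormalization group around the interacting theory.
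\end{abstract}

\maketitle

\section*{Introduction}

Jones proposed to obtain conformal field theories (CFTs) as continuum limits of quantum spin chains.
His inductive limit over the dyadic partitions of the circle produced actions of Thompson's groups instead \cite{J17}, and the rotations turned out to act discontinuously \cite{J18a,KK}.
Brothier and Stottmeister carried the construction over to gauge theory \cite{BS}.
In their abelian models, a constant family of measures gives a state-preserving action of Thompson's group $V$ but no modular time evolution, while suitable heat-kernel states give a time evolution but no action of $F$.
Behind these constructions, and behind the search for a Hamiltonian in \cite{J18b}, lies the question of which CFTs are continuum limits of spin chains at all.
Zini and Wang conjectured an answer for rational theories and settled the Ising case \cite{ZW}.
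We answer the question for all unitary theories that satisfy the axioms of Section \ref{sec:axioms}, with no assumption of rationality or integrability.

Here is an outline of the construction.
A boundary condition allows one to open a tiny hole at each integer point of a circle, which factorizes the state space into intervals.
These are the sites.
The interaction between two sites closes the hole between them, glues a thin lens-shaped surface across it, and opens the hole again.
We compress this operator to a finite-dimensional subspace and add a one-site term depending on finitely many parameters.
The imaginary time evolution is then an average over Poisson stacks of lenses.
Their geometry fluctuates everywhere, and the compression acts at all times, so neither effect is a perturbation of small norm.
We show nevertheless that the chain is the CFT dressed with a dilute gas of polymers.
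Reflections reduce this statement to an operator norm estimate on a circle with four sites, which we prove by a compactness argument.
A stable manifold theorem then tunes the parameters so that the polymers disappear at large distances.

Write $\cH$ for the state space of the CFT on the circle, $c$ for its central charge, $D=L_0+\bar L_0$ and $P=L_0-\bar L_0$.
Given a Hilbert space $E$ and $h\in\End(E\ot E)$, put
$$H_N=\sum_{j\in\Z/N\Z}h_{j,j+1}\ \text{ on } E^{\ot N},$$
and let $R_N$ be the cyclic shift, oriented like the rotation $e^{2\pi iP/N}$.
Throughout, $N$ tends to infinity along the powers of $2$.

\begin{letterthm}\label{thm:A}
Consider a CFT with a boundary condition in the sense of Section \ref{sec:axioms}, and let $\Dm>2$.
There exist a finite-dimensional Hilbert space $E$ and a self-adjoint $h\in\End(E\ot E)$ such that, for all dyadic rationals $\alpha$ and $\beta>0$,
$$\Tr\big(e^{-\beta NH_N}R_N^{\alpha N}\big)=\Tr\big(e^{-2\pi\beta(D-c/12)}e^{2\pi i\alpha P}\big)+O(N^{2-\Dm}).$$
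In particular, if $e_k(N)$ and $\Delta_k$ are the eigenvalues of $H_N$ and $D$ in increasing order with multiplicity, then for each $k$
$$e_k(N)=\frac{2\pi}{N}\Big(\Delta_k-\frac c{12}\Big)+o(1/N).$$
\end{letterthm}

The fields converge as well.
For $\phi\in\End(E)$, let $\phi(j,k)$ denote the insertion of $\phi$ at the site $j$, at an imaginary time averaged over $[k-\frac12,k+\frac12]$.
Write $\langle\cdots\rangle_N$ for the left-hand trace in Theorem \ref{thm:A} with such time-ordered insertions.
Write $\langle\cdots\rangle$ for unnormalized correlation functions of the CFT on the torus with periods $(1,0)$ and $(\alpha,\beta)$.

\begin{letterthm}\label{thm:B}
The chain of Theorem \ref{thm:A} can be chosen so that, to every eigenvector $v$ of $D$ with eigenvalue $\Delta(v)\leq\Dm$, there corresponds $\phi_v\in\End(E)$ with the following property.
For all distinct points $z_1,\dots,z_\ell$ of the torus with dyadic coordinates,
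$$N^{\Delta(v_1)+\cdots+\Delta(v_\ell)}\big\langle\phi_{v_1}(Nz_1)\cdots\phi_{v_\ell}(Nz_\ell)\big\rangle_N\longrightarrow\big\langle v_1(z_1)\cdots v_\ell(z_\ell)\big\rangle .$$
\end{letterthm}

In contrast with the limits of \cite{J18a}, the dyadic rotations thus extend continuously, and there is a time evolution with energy bounded below.

\begin{lettercor}\label{cor:C}
There are partial isometries $\iota_N:\cH\to E^{\ot N}$, with $\iota_N^*\iota_N\to1$ strongly, such that
$$e^{isNH_N}\iota_N-\iota_Ne^{2\pi is(D-c/12)}\quad\text{and}\quad R_N^{\alpha N}\iota_N-\iota_Ne^{2\pi i\alpha P}$$
tend to zero on each vector of $\cH$, for all real $s$ and dyadic $\alpha$.
\end{lettercor}

The closest earlier work is that of Brehm and Runkel \cite{BR}, who obtain lattice models by cutting holes in a CFT and truncating the states between the holes; see also \cite{CCGH}, and \cite{OT} for the operator that opens a hole.
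We take the use of holes from them.
They expect, but do not prove, that their models flow back to the original CFT.
Moreover those models live in discrete time, and the logarithm of a transfer matrix is not a finite-range Hamiltonian.
Operator-algebraic continuum limits of Hamiltonians are known for free fields \cite{MMST,OS}.
In statistical mechanics, conformal invariance is known for particular models with $c\leq1$, such as the Ising model \cite{CHI} and, recently, six-vertex and random-cluster models \cite{DKLM,ADHLM,OAI}.

Several of our tools are classical.
The Poisson representation is that of Aizenman and Nachtergaele \cite{AN}.
Iterated reflections go back to the chessboard estimates \cite{FILS}.
The treatment of small and large polymers follows Brydges and Yau \cite{BY,BBS}, with the operator product expansion in place of Gaussian integration.
The compactness argument is modelled on the spectral convergence of \cite{KS}.

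The scope of the results has three limits.
First, the CFT is the input, so we do not decide whether every subfactor comes from a CFT.
Second, the axioms are hypotheses.
They are expected to hold for all unitary rational theories and several parts of them are theorems (Remark \ref{rem:axioms}), but we do not verify the full list for a particular model.
Third, $E$ and $h$ are not explicit and the lengths are dyadic.
Nothing is claimed about a prescribed chain such as the Temperley--Lieb chain.

Section \ref{sec:prelim} contains the axioms and a stability bound.
Section \ref{sec:RG} constructs the renormalization map and its stable manifold.
Section \ref{sec:chain} constructs the Hamiltonian and proves the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal field theories}\label{sec:axioms}
A \emph{surface} is a compact oriented Riemannian surface whose boundary consists of a \emph{physical} part and of disjoint \emph{cuts}.
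A cut is a finite union of smooth circles and intervals.
The intervals end orthogonally on straight pieces of the physical boundary.
Surfaces may be glued along isometric cuts, so metrics are piecewise smooth.
We write $\partial\Sigma$ for the cuts of $\Sigma$ and $\overline\Sigma$ for $\Sigma$ with the opposite orientation.

A \emph{CFT with a boundary condition} consists of the following data and axioms, cf.~\cite{Segal,Lew}.
\begin{enumerate}
\item[(C1)] Each oriented cut $\gamma$ has a separable Hilbert space $\cH(\gamma)$, functorial for diffeomorphisms that are isometric near the end points.
Disjoint unions go to tensor products and reversal of orientation to complex conjugation.
Each surface has an \emph{amplitude} $Z(\Sigma)\in\cH(\partial\Sigma)$.
It is invariant under isometries, multiplicative under disjoint unions and continuous in smooth families.
\item[(C2)] Gluing along cuts corresponds to contraction of amplitudes.
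\item[(C3)] $Z(\overline\Sigma)=\overline{Z(\Sigma)}$.
Hence $\|Z(\Sigma)\|^2$ is the amplitude of the double of $\Sigma$ along its cuts.
\item[(C4)] If $\Sigma$ has a smooth metric and no interval cuts, multiplying the metric by $e^{2\sigma}$ multiplies the amplitude by
$$\exp\Big(\frac c{24\pi}\int_\Sigma(|d\sigma|^2+2K\sigma)+\frac c{12\pi}\oint k\sigma\Big),$$
where $K$ is the Gauss curvature and $k$ the geodesic curvature of the boundary.
\item[(C5)] Let $\cH$ be the space of the unit circle, on which rotations act as $e^{i\varphi P}$.
The cylinder of height $s$ has amplitude $e^{-s(D-c/12)}$, where $D\geq0$ and the kernel of $D$ is spanned by the amplitude $\Omega$ of the unit disc.
A disc with physical boundary has positive amplitude.
\end{enumerate}
Amplitudes are Hilbert--Schmidt, so $D$ has finite-dimensional eigenspaces $\cH_\Delta$ and discrete spectrum.

The last two axioms express locality on a cut.
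Let $\gamma$ be a cut with arc length $x$, and $f\geq0$ a smooth function on $\gamma$ that is constant near the end points.
The \emph{layer} of \emph{lapse} $f$ and height $s$ is $\gamma\times[0,s]$ with the metric $dx^2+f(x)^2dy^2$ and physical sides.
Above the zeros of $f$ it is \emph{thin}: its top and bottom are identified, and the metric of $\gamma$ plays no role.
A \emph{hole} of size $r$ is the square $[-r,r]^2$ with physical boundary, its corners being rounded in a fixed, symmetric and scale invariant way.
Above an open set where $f$ is a positive constant, we may remove from a layer discs bounded by cuts, and half-holes centred on its top or bottom.
\begin{enumerate}
\item[(C6)] Each such layer has an amplitude, which is a bounded operator from its bottom and the removed discs to its top.
Layers may be glued to each other and to surfaces, and (C1)--(C3) remain valid.
The amplitude is a bounded operator as long as a thin part remains, and a vector otherwise.
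\item[(C7)] If nothing is removed, the amplitude of the layer is $e^{-sT(f)}$.
The operators $T(f)$ on $\cH(\gamma)$ are self-adjoint and bounded below, and they have a common core on which $T(f)$ is linear in $f$.
\end{enumerate}

We use three consequences of (C6).
\begin{itemize}
\item Layers whose lapses have disjoint supports give the same object when glued in either order, so their amplitudes commute.
\item A layer supported in a compact subinterval of the interior of $\gamma$ can be placed on any cut containing that subinterval.
Its norm depends only on whether the component containing it is a circle or an interval.
\item A stack of layers whose lapses have a positive sum is Hilbert--Schmidt.
\end{itemize}

\begin{remark}\label{rem:axioms}
The operator $T(f)$ is the smeared energy density.
The properties in (C7) are the usual ones for positive energy representations of the Virasoro algebra \cite{BSM,FH}.
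Thin parts were introduced by Henriques and Tener to relate Segal's axioms to conformal nets.
Their amplitudes are constructed for free fermions in \cite{Ten}, and in genus zero for the vacuum sector of every conformal net in \cite{HT}.
Gluing along intervals is proved for Liouville theory and for compactified free fields in \cite{GRW,XX}.
\end{remark}

\subsection{Observables}
A \emph{region} is a compact subsurface with smooth boundary of the plane or of a flat torus, the whole boundary being a cut.
An \emph{observable} in a region $U$ is a vector of $\cH(\partial U)$.
Given observables in disjoint regions $U_1,\dots,U_n$ inside the interior of $U$, we contract them with the amplitude of $U\setminus\bigcup U_i$.
The result is their \emph{product} in $U$, called \emph{inclusion} if $n=1$.
Products are associative by (C2).
If $U$ is a torus, the product is a number, written $\langle\cdots\rangle$.

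Translations act unitarily on observables, and the time reflection $\Theta(x,y)=(x,-y)$ acts antiunitarily.
Let $d_\lambda:\cH(\partial U)\to\cH(\partial(\lambda U))$ be the unitary induced by $z\mapsto\lambda z$, multiplied by $\lambda^{c\chi(U)/6}$, where $\chi$ is the Euler characteristic.
By (C4) these maps commute with products, and $d_\lambda$ preserves expectations on tori.

Let $B_\rho(z)$ be the disc of radius $\rho$ about $z$.
Comparing a flat annulus with a cylinder by (C4) and (C5), we find that the inclusion of $d_\rho v$ in $B_1(0)$ is $\rho^Dv$.
So for $v\in\cH_\Delta$ the observables $\rho^{-\Delta}d_\rho v$ in the discs $B_\rho(0)$ are compatible with inclusions.
Their translate to $z$ is the \emph{point field} $v(z)$.
It satisfies $d_\lambda v(z)=\lambda^\Delta v(\lambda z)$, and $\Omega(z)$ is the empty disc.
Every observable $\psi$ in $B_\rho(z)$ has a convergent expansion $\psi=\sum_\Delta\psi_\Delta(z)$, unchanged by inclusion in a larger concentric disc, and
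\begin{equation}\label{eq:norm}
\|d_\rho^{-1}\psi\|^2=\sum_\Delta\rho^{-2\Delta}\|\psi_\Delta\|^2 .
\end{equation}

\begin{lemma}\label{lem:triangular}
For $v\in\cH_\Delta$, the expansion of $v(z)$ about any other point is $v$ plus components of dimension greater than $\Delta$.
\end{lemma}
\begin{proof}
For $|z|<1$, let $\tau_zv\in\cH$ be the inclusion of $v(z)$ in $B_1(0)$.
Dilating gives $\lambda^D\tau_zv=\lambda^\Delta\tau_{\lambda z}v$ for $0<\lambda\leq1$.
Hence the component of $\tau_{\lambda z}v$ in $\cH_{\Delta'}$ is $\lambda^{\Delta'-\Delta}$ times that of $\tau_zv$.
Since $\tau_{\lambda z}v\to v$ as $\lambda\to0$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:hole}
There are numbers $\mathfrak n(r)>0$ such that the amplitude of $B_\rho(0)$ with a central hole of size $r$, divided by $\mathfrak n(r)$, tends to $Z(B_\rho(0))$ as $r\to0$.
\end{lemma}
\begin{proof}
Let $b\in\cH$ be the amplitude of $B_1(0)$ with a hole of size $1/2$.
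By (C5) we have $b_0=g\Omega$ with $g>0$.
An annulus has Euler characteristic zero, so the hole of size $r$ is the observable $(2r)^{-c/6}\sum_\Delta(2r)^\Delta b_\Delta(0)$.
Take $\mathfrak n(r)=g(2r)^{-c/6}$ and use \eqref{eq:norm}.
\end{proof}

\subsection{A stability bound}
A \emph{tile} is a square together with a subsurface.
We require the boundary curves of the subsurface to avoid the corners of the square, and to be straight and orthogonal to its sides where they meet them.

\begin{lemma}\label{lem:stability}
For each finite set of tiles there is $C$ with the following property.
If a square grid cuts a region $\Sigma$ into $n$ nonempty tiles from this set, then $\|Z(\Sigma)\|\leq C^n$.
On a torus we assume that the periods lie in twice the grid lattice.
\end{lemma}
\begin{proof}
The square of the norm is the amplitude of the double of $\Sigma$.
The doubled vertical lines separate this surface into the even and the odd columns.
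By (C2), (C3) and the Cauchy--Schwarz inequality, its amplitude is at most the geometric mean of the amplitudes of the doubles of these two parts.
The horizontal lines cut the new doubles into pieces, each made of four copies of one tile.
The Cauchy--Schwarz inequality between even and odd rows bounds their amplitudes by the product of the norms of the amplitudes of the pieces.
Only finitely many different pieces occur.
\end{proof}

\section{Renormalization: construction of a stable manifold}\label{sec:RG}

\subsection{Polymers}
Put $L=512$.
The lattice $\bL$ is $\Z^2$ or a finite quotient $\Z^2/\Gamma$ with $\Gamma\subset16\Z^2$, with the sup distance.
A \emph{polymer} is a nonempty finite subset $X\subset\bL$ that is connected for the relation ``distance at most $5$''.
It is \emph{small} if $|X|\leq16$ and \emph{large} otherwise.
Two polymers are \emph{compatible} if their distance exceeds $5$.

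Let $U(X)$ be the union of the squares $x+[-\frac52,\frac52]^2$, $x\in X$, with all corners rounded in a fixed symmetric way within distance $1/4$.
Squares that touch only at a corner are thereby separated.
Compatible polymers have disjoint regions.

An \emph{activity} $K$ assigns to each polymer $X$ an observable $K(X)$ in $U(X)$.
For a weight $Q>1$, to be chosen later, put
$$\|K\|=\sup_x\sum_{X\ni x}Q^{|X|-1}\|K(X)\|,\qquad \|K\|^+=\sup_x\sum_{X\ni x}2^{|X|}Q^{|X|-1}\|K(X)\|.$$
On a torus, the partition function is the sum over families of pairwise compatible polymers, including the empty family:
$$\cZ(K)=\sum_{\{X_1,\dots,X_n\}}\langle K(X_1)\cdots K(X_n)\rangle .$$

\subsection{The renormalization map}
For $x\in\Z^2$, let $p(x,\cdot)$ be the uniform probability on the points $y$ such that $Ly$ is nearest to $x$ in each coordinate.
Then $\sum_xp(x,y)=L^2$.
We attach to each polymer $X$ a probability $q(X,\cdot)$ on the polymers of the coarse lattice.
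For small $X$ it is carried by single points, with
$$q(X,\{y\})=\frac1{|X|}\sum_{x\in X}p(x,y).$$
For large $X$ it is the point mass at the polymer $Y_X=\bigcup_{x\in X}\supp p(x,\cdot)$.
Define
\begin{equation}\label{eq:R}
(\cR K)(Y)=\sum_{\{X_1,\dots,X_n\}}\ \sum_{Y_1\cup\dots\cup Y_n=Y}\Big(\prod_iq(X_i,Y_i)\Big)\,d_{1/L}\big(K(X_1)\cdots K(X_n)\big),
\end{equation}
where the $X_i$ are compatible and the product is taken in $LU(Y)$.
This makes sense because small polymers have diameter at most $75$, so that $U(X_i)$ lies within distance $L/2+78$ of $LY_i$.
The map $\cR$ commutes with $\Theta$ and preserves translation invariance.
It sends activities on $\Z^2/L\Gamma$ to activities on $\Z^2/\Gamma$.

Write $\cR=\Lambda+\cN$, where $\Lambda$ collects the terms with $n=1$ and $X_1$ small.
Thus $\Lambda K$ is carried by one-point polymers.
Let $\Lambda'$ be the linear part of $\cN$.
It only involves large polymers.

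\begin{proposition}\label{prop:R}
On tori we have $\cZ(\cR K)=\cZ(K)$.
For each $\vartheta>0$ there is $Q$ such that, uniformly in the lattice, $\|\Lambda'K\|^+\leq\vartheta\|K\|$ and $\cR$ is a bounded holomorphic map from a ball about $0$ for $\|\cdot\|$ into the space with norm $\|\cdot\|^+$.
\end{proposition}
\begin{proof}
Insert $\sum_{Y_i}q(X_i,Y_i)=1$ in $\cZ(K)$ and group the factors according to the connected components of $\bigcup Y_i$.
Polymers attached to compatible coarse polymers are automatically compatible, so we obtain $\cZ(\cR K)$.

The grid with vertices $L\Z^2$ cuts $LU(Y)\setminus\bigcup U(X_i)$ into at most $49|Y|$ tiles from a finite set.
Also $|\chi(U(Y))|\leq C|Y|$.
By Lemma \ref{lem:stability}, there is $C_1$ independent of $Q$ such that each term of \eqref{eq:R} has norm at most $C_1^{|Y|}\prod_iq(X_i,Y_i)\|K(X_i)\|$.

A large polymer $X$ is visited by a walk with fewer than $2|X|$ steps of length at most $5$.
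Split the walk into at most $1+|X|/25$ pieces of at most $50$ steps.
Each piece has diameter less than $L/2$ and accounts for at most $4$ points of $Y_X$.
Hence $|Y_X|\leq4+4|X|/25\leq|X|/2$.
If $y\in Y_X$, then $X$ contains one of $(L+1)^2$ given points.
For $Q\geq2eC_1$ it follows that
$$\|\Lambda'K\|^+\leq(L+1)^2(2C_1/Q)^8\|K\|,$$
and we choose $Q$ accordingly.

Give the pair $(X,Y)$ the weight $\omega(X,Y)=q(X,Y)\|K(X)\|(2QC_1)^{|Y|}$.
The same counting yields
$$a:=\sup_y\sum_{(X,Y):\,Y\ni y}e^{|Y|}\omega(X,Y)\leq C_Q\|K\| .$$
Each family in \eqref{eq:R} with $y\in Y$ has a spanning tree, rooted at a pair whose coarse polymer contains $y$, in which adjacent coarse polymers are at distance at most $5$.
Let $a_m$ be the supremum over $y$ of the total weight of such trees of depth at most $m$.
Then $a_0\leq a$ and
$$a_{m+1}\leq\sup_y\sum_{(X,Y):\,Y\ni y}\omega(X,Y)\,e^{121|Y|a_m}.$$
If $121a\leq1$, induction gives $a_m\leq a$ for all $m$.
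So the power series \eqref{eq:R} converges absolutely and $\|\cR K\|^+\leq a$.
\end{proof}

\subsection{The linear part}
Fix $\Dm>2$ and put $\cV=\bigoplus_{\Delta\leq\Dm}\cH_\Delta$.
Choose $\Delta_+>\Dm$ such that $D$ has no eigenvalue in $(\Dm,\Delta_+)$, and choose $\theta$ with
$$L^{2-\Delta_+}<\theta<L^{2-\Dm}<1.$$
We use two Banach spaces of activities on $\Z^2$.
The space $\cB$ consists of the translation invariant ones, and $\cB^\bullet$ of those carried by polymers containing $0$.
For $K\in\cB$ and $J\in\cB^\bullet$ define observables in $B_{120}(0)$ by
$$\Phi(K)=\sum_{X\ni0\text{ small}}\frac{K(X)}{|X|},\qquad \Phi(J)=\sum_{X\text{ small}}J(X).$$
Let $\pi K,\pi J\in\cV$ be the parts of their expansions of dimension at most $\Dm$.
We embed $\cV$ in $\cB$ by $K(\{x\})=v(x)$, and in $\cB^\bullet$ by $J(\{0\})=v(0)$.
In both cases $\pi$ is a projection onto $\cV$.
There are finitely many small shapes, so $\Phi$ and $\pi$ are bounded independently of $Q$.

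\begin{lemma}\label{lem:linear}
With constants independent of $Q$, the following hold.
\begin{enumerate}
\item On $\cB$, the map $\Lambda$ is bounded and preserves $\ker\pi$, where $\|\Lambda^k\|\leq CL^{k(2-\Delta_+)}$.
The map $\pi\Lambda$ is triangular on $\cV$, with eigenvalues $L^{2-\Delta}$.
\item For $J\in\cB^\bullet$ and $k\geq1$, the activity $\Lambda^kJ$ is carried by $\{0\}$ and equals $\sum_\Delta L^{-k\Delta}\Phi(J)_\Delta(0)$ there.
\end{enumerate}
\end{lemma}
\begin{proof}
By definition, $(\Lambda^kK)(\{0\})$ is the dilation by $L^{-k}$ of a positive combination, of total mass $L^{2k}$, of translates of $\Phi(K)$ by vectors of sup norm at most $L^k$.
Include each translate in the disc of radius $L^k$ about its own centre.
After dilation it is an observable in a unit disc with centre in $[-1,1]^2$.
If $\pi K=0$, its norm is at most $C(120/L^k)^{\Delta_+}\|K\|$ by \eqref{eq:norm}.
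The inclusions of these discs in $U(\{0\})$ are uniformly bounded, by continuity.
This gives the bounds in (1), and Lemma \ref{lem:triangular} gives the other assertions.
For (2), note that a small polymer $X\ni0$ has $q(X,\{0\})=1$.
\end{proof}

For sequences we write $\|x\|_\mu=\sup_k\mu^{-k}\|x_k\|$.

\begin{lemma}\label{lem:dichotomy}
Let $B$ be a bounded operator on a Banach space and $\pi_u$ a finite rank projection whose kernel is $B$-invariant.
Suppose that the spectral radius of $B$ on $\ker\pi_u$ is less than $\mu$, and that the eigenvalues of $\pi_uB$ on the range of $\pi_u$ have modulus greater than $\mu$.
Given $y\in\ker\pi_u$ and a sequence $F$ with $\|F\|_\mu<\infty$, there is a unique sequence $x$ with
$$x_{k+1}=Bx_k+F_k,\qquad(1-\pi_u)x_0=y,\qquad\|x\|_\mu<\infty.$$
It satisfies $\|x\|_\mu\leq C(\|y\|+\|F\|_\mu)$.
Moreover $\pi_ux_0$ depends only on $F$, and $\|\pi_ux_0\|\leq C\|F\|_\mu$.
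\end{lemma}
\begin{proof}
Necessarily $\pi_ux_k=-\sum_{j\geq k}(\pi_uB)^{k-j-1}\pi_uF_j$.
The other component is obtained by forward iteration from $y$.
Both are bounded by geometric series.
\end{proof}

In the applications below, Lemma \ref{lem:linear} makes the constant $C$ independent of $Q$.

\subsection{The continuum limit of a polymer gas}
Fix a linear map $\Xi$ from $\cV$ to the observables in $U(\{0\})$.
We assume that $\Xi$ commutes with $\Theta$ and that the part of $\Xi t$ in $\cV$ is $t$.
A \emph{coupling} is a bounded function $t:\bL\to\cV$, with sup norm $|t|$.
It defines an activity $\Xi t$ on one-point polymers, whose value at $\{x\}$ is the translate of $\Xi t_x$.

\begin{definition}
A \emph{$(t_0,\delta)$-family} consists of activities $K_0(t)$, for $|t|\leq t_0$, on $\Z^2$ and on all tori whose periods are long enough, such that:
\begin{enumerate}
\item $K_0(t)(X)$ is a holomorphic function of $t|_X$, and the family commutes with translations and with $\Theta$;
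\item the one-point activities on the tori are those of the plane;
\item $\|K_0(t)\|\leq\delta$ on all lattices, and $\|K_0(t)-\Xi t\|\leq\delta t_0$ on $\Z^2$.
\end{enumerate}
\end{definition}

\begin{theo}\label{theo:RG}
There are $Q$ and $\delta>0$, depending only on the CFT, $\Dm$ and $\Xi$, such that every $(t_0,\delta)$-family has the following property.
There is a $\Theta$-invariant $t^*\in\cV$, and for each eigenvector $v\in\cV$ of $D$ an element $u(v)\in\cV$, such that for every lattice $\Gamma\subset\R^2$ with dyadic generators, the partition function on $\Z^2/N\Gamma$ satisfies
$$\cZ(K_0(t^*))=Z(\R^2/\Gamma)+O(N^{2-\Dm}).$$
Moreover, for distinct dyadic points $z_i$ of $\R^2/\Gamma$,
$$N^{\sum\Delta(v_i)}\,\partial_{s_1}\cdots\partial_{s_\ell}\big|_{s=0}\,\cZ\Big(K_0\Big(t^*+\sum_is_iu(v_i)1_{Nz_i}\Big)\Big)\longrightarrow\langle v_1(z_1)\cdots v_\ell(z_\ell)\rangle .$$
\end{theo}
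\begin{proof}
We choose $\vartheta$ small compared with the constants that do not depend on $Q$.
We then take $Q$ from Proposition \ref{prop:R}, and finally $\delta$ small.
By the Cauchy estimates, on a ball of radius $C\delta$ the derivative of $\cN$ satisfies
\begin{equation}\label{eq:DN}
\|d\cN(K)-\Lambda'\|\leq C_Q\|K\|,\qquad\|d\cN(K)\|\leq2\vartheta .
\end{equation}

\emph{Step 1: tuning.}
Apply Lemma \ref{lem:dichotomy} on $\cB$ with $B=\Lambda$, $\pi_u=\pi$, $\mu=\theta$ and $F_k=\cN(K_k)$.
By \eqref{eq:DN} and the contraction principle, each $y\in\ker\pi$ of norm $O(\delta)$ determines a unique trajectory $K_{k+1}=\cR K_k$ with $(1-\pi)K_0=y$ and $\|K_k\|\leq C\|y\|\theta^k$.
The function $\sigma(y)=\pi K_0$ is continuous, commutes with $\Theta$ and satisfies $|\sigma(y)|\leq C\vartheta\|y\|$.
For constant couplings consider
$$t\longmapsto t-\pi K_0(t)+\sigma\big((1-\pi)K_0(t)\big).$$
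Its values have norm at most $C(\delta+\vartheta)t_0\leq t_0/2$.
Brouwer's theorem gives a $\Theta$-invariant fixed point $t^*$ with $|t^*|\leq t_0/2$.
Hence $K_k=\cR^kK_0(t^*)$ satisfies $\|K_k\|\leq C\delta\theta^k$.

\emph{Step 2: tori.}
Fix a power of two $m_0$ with $m_0\Gamma\subset16\Z^2$ and $m_0z_i\in\Z^2$.
Write $N=L^nm$ with $m_0\leq m<Lm_0$, and let $\tilde K_k$, $k\leq n$, be the trajectory of $K_0(t^*)$ on $\Z^2/N\Gamma$.
A one-point activity at step $k$ is computed within distance $4L^k$ of its point, in the original units.
The periods have length at least $16L^k$, so $\tilde K_k$ and $K_k$ agree on one-point polymers.
On the other polymers $\tilde K_{k+1}=\cN(\tilde K_k)$.
Therefore
$$\|\tilde K_{k+1}\|\leq\|K_{k+1}\|+2\vartheta\|\tilde K_k\|,$$
and $\|\tilde K_k\|\leq C\delta\theta^k$ once $4\vartheta\leq\theta$.
The last torus $\Z^2/m\Gamma$ is one of finitely many, and $\cZ$ is a continuous polynomial on it.
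Hence $\cZ(K_0(t^*))=\cZ(\tilde K_n)=Z(\R^2/\Gamma)+O(\theta^n)$, which is the first claim.

\emph{Step 3: one source in the plane.}
Let $v\in\cH_\Delta\subset\cV$.
For $u\in\cV$, let $J(u)\in\cB^\bullet$ be the derivative of $K_0$ at $t^*$ in the direction $u1_0$.
The Cauchy estimate gives $\|J(u)-\Xi u\|\leq2\delta|u|$.
The linearized flow $J_{k+1}=d\cR(K_k)J_k$ preserves $\cB^\bullet$.
We look for $u$ such that $J_0=J(u)$ gives $L^{k\Delta}J_k=v+x_k$ with $x_k\to0$.

Let $\pi_u$ be the part of $\pi$ of dimension at most $\Delta$, with range $\cV_\Delta$, and put $B=L^\Delta\Lambda$.
By Lemma \ref{lem:linear}(2), we have $Bv=v$ and Lemma \ref{lem:dichotomy} applies with some $\mu\in(\theta,1)$.
The map $\pi_uJ$ is close to the identity of $\cV_\Delta$, hence invertible there.
The equations to be solved are
$$x_{k+1}=Bx_k+L^\Delta d\cN(K_k)(v+x_k),$$
$$(1-\pi_u)x_0=(1-\pi_u)J(u),\qquad u=(\pi_uJ|_{\cV_\Delta})^{-1}(v+\pi_ux_0).$$
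Since $\Lambda'v=0$, we have $d\cN(K_k)v=O(\theta^k)$ by \eqref{eq:DN}.
The unknown sequence enters the forcing term with a factor at most $2L^{\Dm}\vartheta$.
So Lemma \ref{lem:dichotomy} turns the system into an affine contraction for $\|\cdot\|_\mu$.
Its solution defines $u(v)$.

\emph{Step 4: several sources on a torus.}
For nonempty $I\subset\{1,\dots,\ell\}$, let $J_k^I$ be the mixed derivative at $s=0$, in the variables $s_i$ with $i\in I$, of the $k$-th activity on the torus, multiplied by $L^{k\sum_I\Delta(v_i)}$.
It is carried by polymers containing all the points $L^{-k}Nz_i$, $i\in I$.
At $k=0$ it is bounded uniformly in $n$, by the Cauchy estimates.
Put
$$\epsilon_k^\emptyset=\|\tilde K_k\|,\qquad\epsilon_k^{\{i\}}=\|J_k^{\{i\}}-v_i\|,\qquad\epsilon_k^I=\|J_k^I\|\quad(|I|\geq2),$$
where $v_i$ is placed at its marked point.
We claim that $\epsilon_k^I\to0$ as $k\to\infty$, uniformly in $n\geq k$.

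For $I=\{i\}$, the one-point part of $J_k^I$ is that of the plane, as in Step 2.
It tends to $v_i$ by Step 3.
Let $b_k$ be the norm of the remaining part.
The map $\Lambda$ produces only one-point polymers, and $\Lambda'$ annihilates them.
So \eqref{eq:DN} gives $b_{k+1}\leq\frac12b_k+C\theta^k$, and the claim follows.

For $|I|\geq2$ we argue by induction.
By the chain rule, $J_{k+1}^I$ is $L^{\sum_I\Delta(v_i)}$ times the sum of $d\cR(\tilde K_k)J_k^I$ and of higher derivatives of $\cR$ at $\tilde K_k$, evaluated on the $J_k^{I'}$ with $I'\subsetneq I$.
Enlarge $m_0$ so that the points $m_0z_i$ are at mutual distance at least $d>5$.
The higher derivatives then vanish when all the errors $\epsilon_k^{I'}$ do, because the marked points are not connected.
Moreover each polymer carrying $J_{k+1}^I$ has at least $d/5$ points.
Using the norm $\|\cdot\|^+$ in Proposition \ref{prop:R}, we get
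$$\epsilon_{k+1}^I\leq C_\ell\,2^{-d/5}\epsilon_k^I+C\sum_{I'\subsetneq I}\epsilon_k^{I'},$$
with $C_\ell$ independent of $d$.
The claim follows for $d$ large.

At $k=n$, the normalized derivative of $\cZ$ therefore differs by $o(1)$ from $\langle\prod v_i(mz_i)\rangle$ on $\R^2/m\Gamma$.
Dilating by $1/m$ gives the second claim.
\end{proof}

\section{Spin chain: construction of a Hamiltonian}\label{sec:chain}

\subsection{The interaction}
Consider the real line or a circle of integer length.
Its integer points are called \emph{bonds} and the intervals between them \emph{sites}.
Fix smooth functions $f,\varphi,\zeta$ with values in $[0,1]$ as follows.
\begin{itemize}
\item $f$ is even, supported in $[-\frac34,\frac34]$ and equal to $1$ on $[-\frac14,\frac14]$, and its translates $f_j=f(\cdot-j)$ have sum $1$.
\item $\varphi$ is even, supported in $(-\frac18,\frac18)$ and equal to $1$ on $[-\frac1{16},\frac1{16}]$.
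\item $\zeta$ is supported in $(\frac14,\frac34)$ and equal to $1$ on $[\frac38,\frac58]$.
\end{itemize}

The construction has five parameters, to be chosen in this order: small positive numbers $\eps,\kappa,r,\eta$, and a finite rank spectral projection $\Pi$ of $T(1)$ on $\cH([r,1-r])$.
The space of a site is the range $E$ of $\Pi$.

To \emph{open} the bond $j$ is to remove $(j-r,j+r)$ from the cut.
Take the layer of lapse $\varphi(\cdot-j)$ and height $\kappa$, and remove from its top a half-hole of size $r$ above $j$.
Let $V_j$ be its amplitude divided by $\mathfrak n(r)^{1/2}$.
This operator opens the bond $j$.
The \emph{gate} at an open bond is
$$G_j=V_je^{-\eps T(f_j)}V_j^* .$$
It is self-adjoint and acts on the two adjacent sites.
By (C6), $V_j$ commutes with every layer supported away from $[j-\frac18,j+\frac18]$.
This includes $V_i$, $V_i^*$ and $e^{-sT(f_i)}$ for $i\neq j$.

The operator $V_j^*V_j$ is the layer of height $2\kappa$ with a normalized hole at its centre.
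Cut out a disc of radius $\kappa/2$ around the hole.
Lemma \ref{lem:hole} and (C6) then give
\begin{equation}\label{eq:VV}
\lim_{r\to0}\|V_j^*V_j-e^{-2\kappa T(\varphi(\cdot-j))}\|=0 .
\end{equation}

We now define the tuning terms.
Let $\cW$ be the linear span of the layers of lapse $\zeta$, of any height, with a point field at the centre.
It is closed under adjoints.
For $w\in\cW$, insert $-w$ in $U(\{0\})$ along the site $(0,1)$ at time $y$, and average over $y\in[-\frac12,\frac12]$.
Call the resulting observable $\Xi_0(w)$.

\begin{lemma}\label{lem:tuning}
There is a linear map $w:\cV\to\cW$ with $w(\Theta t)=w(t)^*$ such that the part in $\cV$ of $\Xi t:=\Xi_0(w(t))$ is $t$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:triangular}, averaging over time acts on the parts in $\cV$ by a unipotent matrix.
So we first show that the observables given by inserting elements of $\cW$ at time $0$ have parts spanning $\cV$.

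Insert a layer of height $s<1/20$.
The new surface is flat on the strip $\frac38<x<\frac58$.
The flat disc of radius $1/10$ about the centre of the layer contains the point $z$ with old coordinates $(\frac12,\frac1{20})$.
Expand a point field $v(z)$ about the centre of this disc.
This shows that the closed span of our observables contains $v(z)$ together with the empty layer.
The empty layer acts as $e^{-sT(\zeta)}$ on a smooth closed cut that contains the site and avoids $z$.
Letting $s\to0$, the closed span contains $v(z)$ alone.
The parts in $\cV$ of these fields span $\cV$ by Lemma \ref{lem:triangular}.

As $\cV$ is finite-dimensional, there is a linear section $w_0$.
Take $w(t)=\frac12(w_0(t)+w_0(\Theta t)^*)$.
\end{proof}

The map $w$, and hence $\Xi$, does not depend on the five parameters.
The interaction is the compression to $E\ot E$
\begin{equation}\label{eq:h}
h=(\Pi\ot\Pi)\Big(\frac{1-G}{\eps}+\big(\eta T(1)+w(t)\big)\ot1\Big)(\Pi\ot\Pi),
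\end{equation}
where $G$ is the gate between the two sites and $t\in\cV$.
It is self-adjoint if $\Theta t=t$.

To compare this chain with the CFT we open only a set $A$ of bonds of the circle.
Let $\cH_A$ be the space of the resulting cut, and $V_A=\prod_{j\in A}V_j:\cH_\emptyset\to\cH_A$.
Let $\Pi_A$ be the product of the projections $\Pi$ on the sites with both ends in $A$.
Put
$$f_A^0=\sum_{j\notin A}f_j,\qquad f_A=f_A^0+\eta\sum_{j\in A}f_j .$$
Then $f_A>0$, and $T(f_A)$ commutes with $\Pi_A$.
For a sum $w$ of one-site layers as above, define on the range of $\Pi_A$
$$H^A(w)=\Pi_A\Big(T(f_A)+\sum_{j\in A}\frac{1-G_j}{\eps}+w\Big)\Pi_A .$$
We extend $e^{-sH^A(w)}$ by zero on $\ker\Pi_A$.
It is of trace class, since $e^{-sT(f_A)}$ is and the other terms are bounded.
If no bond is open, $H^\emptyset(0)=T(1)$ is the Hamiltonian of the CFT.
If all bonds are open, we recover $H_N$.

\subsection{A circle with four bonds}
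In this subsection the circle has length $4$.
On each site, $w$ ranges over a bounded subset of the finite-dimensional space spanned by $w(\cV)$ and its mirror image.

\begin{proposition}\label{prop:four}
There is a sequence of choices of $(\eps,\kappa,r,\eta,\Pi)$ along which the following hold.
We have $\limsup\|V_j\|\leq1$, and $V_j^*V_j\to1$ strongly on $\cH_\emptyset$.
For all $A$ and $s>0$, uniformly in $w$,
\begin{equation}\label{eq:four}
\big\|e^{-sH^A(w)}-V_A\,e^{-sH^\emptyset(w)}\,V_A^*\big\|\longrightarrow0 .
\end{equation}
\end{proposition}
\begin{proof}
Choose $b>0$ with $T(f_j)\geq-b$ on circles and on intervals.
By \eqref{eq:VV}, we may impose $\|V_j\|^2\leq1+\eps$ by taking $\kappa$ and then $r$ small.
Taking $\eta$ small, we may also impose $\eta T(\sum_{j\in A}f_j)\geq-1$ on $\cH_A$.
Then $G_j\leq1+C\eps$, and $H^A:=H^A(0)$ is bounded below uniformly in the parameters.

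\emph{Step 1: strong convergence.}
Fix $\psi\in\cH_\emptyset$ and $s>0$.
Let first $\Pi\to1$ and then $\eta\to0$.
By the Dyson series and (C7), $e^{-sH^A}$ tends strongly to $e^{-sH'}$, where
$$H'=T(f_A^0)+\sum_{j\in A}\eps^{-1}(1-G_j).$$
The commutation properties of the $V_j$ give $G_jV_A=V_A\,e^{-\eps T(f_j)}V_j^*V_j$, and $V_A$ intertwines $e^{-sT(f_A^0)}$.
Hence $e^{-sH'}V_A=V_Ae^{-sH''}$, where
$$H''=T(f_A^0)+\sum_{j\in A}\eps^{-1}\big(1-e^{-\eps T(f_j)}V_j^*V_j\big)\quad\text{on }\cH_\emptyset .$$
Let $r\to0$ and then $\kappa\to0$.
By \eqref{eq:VV}, the factors $V_j^*V_j$ tend strongly to $1$.
Finally let $\eps\to0$.
The resulting self-adjoint operators are uniformly bounded below and converge to $T(1)$ on its core, by (C7).
So their semigroups converge strongly to $e^{-sH^\emptyset}$.

By separability, there is a diagonal sequence of parameters, with $\eps\to0$, along which $V_j^*V_j\to1$ strongly and
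\begin{equation}\label{eq:strong}
\|e^{-sH^A}V_A\psi-V_Ae^{-sH^\emptyset}\psi\|\to0
\end{equation}
for all $A$, all $\psi$ and all rational $s>0$.
The uniform lower bound gives equicontinuity in $s>0$, so \eqref{eq:strong} holds for all $s>0$.

\emph{Step 2: compactness.}
Along this sequence, let $\xi=\Pi_A\xi$ be vectors for which $\|\xi\|$ and $\langle\xi,H^A\xi\rangle$ are bounded above.
We claim that $\xi-V_AV_A^*\xi\to0$ and that the vectors $\psi=V_A^*\xi$ form a precompact set in $\cH_\emptyset$.

Each term of $H^A$ is bounded below, so each has bounded expectation in $\xi$.
Thus the expectation of $T(f_A^0)$ is bounded.
For $j\in A$, put $\xi_j=V_j^*\xi$ and $T_j=T(f_j)+b\geq0$.
Then
$$\|\xi\|^2-O(\eps)\leq\langle\xi_j,e^{-\eps T_j}\xi_j\rangle\leq\|\xi_j\|^2\leq\|\xi\|^2+O(\eps).$$
It follows that
$$\|\xi-V_jV_j^*\xi\|^2\leq\|\xi\|^2-(1-\eps)\|\xi_j\|^2=O(\eps).$$
The operators $V_jV_j^*$ commute and their product is $V_AV_A^*$, so the first assertion holds.

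For $s\geq\eps$ and $\lambda\geq0$ we have $1-e^{-s\lambda}\leq(s/\eps)(1-e^{-\eps\lambda})$.
Hence
$$\|\xi_j-e^{-sT_j}\xi_j\|^2\leq\frac s\eps\langle\xi_j,(1-e^{-\eps T_j})\xi_j\rangle=O(s).$$
Likewise $\|\xi-e^{-sT_\circ}\xi\|^2=O(s)$ for $T_\circ=T(f_A^0)+4b\geq0$.
Apply the operators $V_i^*$, which intertwine these semigroups.
We obtain
$$\|\psi-M_s\psi\|=O(\sqrt s),\qquad M_s=e^{-sT_\circ}\prod_{j\in A}e^{-sT_j}.$$
The operator $M_s$ on $\cH_\emptyset$ does not depend on the parameters.
It is compact by (C6), because the lapses have sum $1$.
As $s$ is arbitrary, the vectors $\psi$ form a totally bounded set.

\emph{Step 3: norm convergence.}
Let $\mathsf D$ be the difference in \eqref{eq:four} for $w=0$.
It is self-adjoint and uniformly bounded, and $\mathsf DV_A\psi\to0$ for each fixed $\psi$ by Step 1.
Let $\xi'$ be any sequence of unit vectors.
Step 2 applies to $\xi=e^{-sH^A}\xi'$, and $e^{-sH^\emptyset}$ is compact.
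So every subsequence has a further subsequence along which $\mathsf D\xi'-V_A\psi\to0$ for some fixed $\psi$.
Then
$$\|\mathsf D\xi'\|^2=\langle\xi',\mathsf DV_A\psi\rangle+o(1)\to0 .$$
Thus $\|\mathsf D\|\to0$.

For general $w$, use the Dyson series in $w$.
We have $V_A^*wV_A=wV_A^*V_A\to w$ strongly, and this factor stands between compact operators.
So each term converges in norm.
Dominated convergence gives \eqref{eq:four}, uniformly because the terms are multilinear in $w$.
\end{proof}

We index this sequence of parameters by $\nu$.

\subsection{The polymer expansion}
A point $(j,k)\in\bL$ will be called a \emph{cell}.
It stands for the bond $j$ during the time interval $[k-\frac12,k+\frac12]$.
Given a set $S$ of cells and a coupling $t$, define a \emph{hybrid} system as follows.
During the $k$-th interval, the open bonds are $A_k=\{j:(j,k)\in S\}$.
The system then evolves with $H^{A_k}(w)$, where $w$ equals $w(t_{j,k})$ on the site $(j,j+1)$.
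At half-integer times we insert $V_j$ for each bond that opens, and $V_j^*$ for each bond that closes.

This is a local modification of the flat surface.
To see it, expand the evolution in the bounded terms.
We get an expectation over independent Poisson processes of rate $1/\eps$ on the open bonds, with a gate at each event, and a Dyson series in the $w$'s.
Each term is a surface, with projections $\Pi$ inserted along the truncated sites.
It differs from the flat surface only in the rectangles $(j-1,j+1)\times[k-\frac12,k+\frac12]$ of the cells in $S\cup\supp t$.
So if a polymer $X$ contains $S\cup\supp t$, we obtain an observable $O_X(S,t)$ in $U(X)$.
Absolute convergence of the expansion is checked in the next proof.

Define
\begin{equation}\label{eq:K0}
K_0(t)(X)=\sum_{S\subset X}(-1)^{|X\setminus S|}\,O_X(S,t1_S).
\end{equation}
On a torus, let $\cZ_S$ be the amplitude of the hybrid given by $(S,t1_S)$.
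For $Y\subset\bL$, the sum $\sum_{S\subset Y}(-1)^{|Y\setminus S|}\cZ_S$ is the expectation of the product of the $K_0(t)(X)$ over the connected components $X$ of $Y$.
Summing over $Y$ gives
\begin{equation}\label{eq:exact}
\cZ(K_0(t))=\cZ_{\bL}.
\end{equation}
For constant $t$, the right-hand side is the partition function of the chain \eqref{eq:h}.

\begin{proposition}\label{prop:bare}
There are a constant $C$ and numbers $0<a_\nu\to0$ such that, for $\nu$ large and $|t|\leq1/2$,
\begin{equation}\label{eq:bare}
\|K_0(t)(X)\|\leq C^{|X|}(a_\nu+|t|)^{|X|/8}.
\end{equation}
This holds on $\Z^2$ and on all tori whose periods are long enough, depending on $\nu$.
Moreover, for fixed $S\subset X\subset\Z^2$, we have $O_X(S,t)-O_X(\emptyset,t)\to0$ as $\nu\to\infty$, uniformly in $t$.
\end{proposition}
\begin{proof}
Choose a class modulo $2\Z^2$ that contains at least $|X|/4$ cells of $X$, and call these cells \emph{selected}.
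In \eqref{eq:K0}, fix the status of all the other cells, at the cost of a factor $2^{|X|}$.
Let $\Psi$ be the remaining alternating sum over the selected cells.

Cut the plane or torus into \emph{blocks} $y+[-1,1]^2$, with $y$ in the chosen class.
Call a block \emph{inner} if its centre is within distance $1$ of $X$.
The inner blocks contain all the modifications and lie in the interior of $U(X)$.
The other blocks meet $U(X)$ in flat tiles from a finite set.
A selected cell affects only the block centred at it.
In particular, it does not affect which bonds are open on the top and bottom of that block.

\emph{Vertical cuts.}
The number $\|\Psi\|^2$ is an amplitude on the double of $U(X)$, with independent Poisson processes on the two sheets.
Cut along the vertical sides of the blocks, which lie on bonds carrying no selected cell.
Where such a bond is closed, the cut is a straight line in a flat strip.
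Where it is open, the cut consists of one interval through each gate, joining its two half-holes.
The layers $V_j$ and $V_j^*$ at the transitions are cut in the same way, and scalar factors are shared equally between the two sides.
No projection $\Pi$ and no $w$ meets a cut.

Fix the Poisson events $\omega$ on the cut bonds.
They determine the cut, hence a Hilbert space.
Inside each column, perform the remaining Poisson averages, the Dyson series and the alternating sums.
The even and the odd columns then give two vectors $\Psi_e(\omega)$ and $\Psi_o(\omega)$ of that space, and
$$\|\Psi\|^2=\mathbf E\langle\Psi_e,\Psi_o\rangle\leq\big(\mathbf E\|\Psi_e\|^2\big)^{1/2}\big(\mathbf E\|\Psi_o\|^2\big)^{1/2}.$$
Each cut bond is adjacent to exactly one column of each parity.
So the right-hand side is the product over all columns of the square roots of their doubled amplitudes.

\emph{Doubled blocks.}
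Doubling across both vertical sides turns an inner block into a cylinder of height $2$ over a circle with four bonds.
On the two seams, each half-gate is glued to its mirror image.
This restores the full gate, driven by a single Poisson process of rate $1/\eps$.
The two copies of the central bond carry independent processes.
After averaging, the doubled block is therefore a hybrid on the circle with four bonds.
Explicitly, it is an operator
$$e^{-\frac12H^{A''}(w'')}\,\mathsf T_{A''A'}\,e^{-H^{A'}(w')}\,\mathsf T_{A'A}\,e^{-\frac12H^{A}(w)},\qquad\mathsf T_{A'A}=V_{A'\setminus A}V_{A\setminus A'}^* .$$
We have $V_{A'}^*\mathsf T_{A'A}V_A=\prod_{j\in A\cup A'}V_j^*V_j\to1$ strongly.
By Proposition \ref{prop:four} and compactness, the block operator differs by $o(1)$ in norm from
\begin{equation}\label{eq:block}
V_{A''}\,e^{-\frac12H^\emptyset(w'')}e^{-H^\emptyset(w')}e^{-\frac12H^\emptyset(w)}\,V_A^* .
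\end{equation}
In particular its norm is bounded uniformly in $\nu$.
The operator \eqref{eq:block} does not depend on $A'$, and it depends on the $w$'s only through a term $O(|t|)$.
If the central cell is selected, the doubled block is an alternating sum of four such operators with the same $A$ and $A''$.
Its norm is thus at most $C(a_\nu+|t|)$, for suitable $a_\nu\to0$.

\emph{Horizontal cuts.}
Cut the doubled columns at the block boundaries, and cut the non-inner blocks once more at mid-height.
The latter give vectors from a finite list that does not depend on $\nu$.
The amplitude is the inner product of their upper halves with their lower halves, with the operators of the inner blocks in between.
So it is at most the product of the norms of these vectors and of the operator norms of the inner blocks.
There are at most $C|X|$ blocks.
Each selected cell appears on both sheets.
Therefore
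$$\|\Psi\|^2\leq C^{|X|}(a_\nu+|t|)^{|X|/4},$$
which gives \eqref{eq:bare} in the plane.

On a torus, a doubled column may also contain closed loops made only of inner blocks.
Such a loop contributes a trace.
We bound one of its blocks in trace norm, losing a factor that depends only on $\nu$.
If $M$ is the length of the shortest period, there are at most $C|X|/M$ loops.
The total loss is thus at most $2^{|X|}$ for $M$ large.

The same cuts apply to a single term of the Poisson and Dyson expansions with $n$ insertions.
They bound it by $C_\nu^{|X|+n}$, using H\"older's inequality for Schatten norms on the loops.
This justifies the absolute convergence and the rearrangements above.

For the last assertion, remove the cells of $S$ one at a time, keeping $t$ fixed.
At each step select only the cell being removed.
The four operators of its doubled block then have the same approximation \eqref{eq:block}.
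So that block has norm $o(1)$, while the others stay bounded.
\end{proof}

\subsection{The continuum limit of the chain}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Take $\Xi$ from Lemma \ref{lem:tuning}, and then $Q$ and $\delta$ from Theorem \ref{theo:RG}.
The activities \eqref{eq:K0} are holomorphic in $t|_X$ and commute with translations and with $\Theta$.
Their one-point values on tori are those of the plane.

At most $C^m$ polymers of size $m$ contain a given point.
By \eqref{eq:bare} there is therefore $t_1>0$ such that $\|K_0(t)\|\leq\delta$ for $|t|\leq t_1$ and $\nu$ large, on the plane and on all large enough tori.
The series defining the norm is dominated uniformly in $\nu$.
By the last assertion of Proposition \ref{prop:bare}, $K_0(t)$ converges in norm on $\Z^2$, uniformly for $|t|\leq t_1$, to
$$K^\infty(t)(X)=\sum_{S\subset X}(-1)^{|X\setminus S|}\,O_X(\emptyset,t1_S).$$
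This function is bounded and holomorphic, and it vanishes at $t=0$.
The linear term of $O_X(\emptyset,t1_S)$ is a sum over the cells of $S$.
So the linear term of $K^\infty(t)$ is carried by one-point polymers, where it equals $\Xi t$.
Hence $\|K^\infty(t)-\Xi t\|\leq C|t|^2$.

Choose $t_0\leq t_1$ with $Ct_0\leq\delta/2$.
Then fix $\nu$ so large that $\|K_0(t)-K^\infty(t)\|\leq\delta t_0/2$ for $|t|\leq t_0$.
We now have a $(t_0,\delta)$-family.
Let $t^*$ and $u(v)$ be given by Theorem \ref{theo:RG}.
Define $h$ by \eqref{eq:h} with $t=t^*$, and put $\phi_v=-\Pi w(u(v))\Pi$.
The operator $h$ is self-adjoint and does not depend on $N$.

Let $\Gamma$ be generated by $(1,0)$ and $(\alpha,\beta)$.
By \eqref{eq:exact}, on $\Z^2/N\Gamma$ we have $\cZ(K_0(t^*))=\Tr(e^{-\beta NH_N}R_N^{\alpha N})$.
Differentiating the coupling in a cell $(j,k)$ in the direction $u(v)$ inserts $\phi_v(j,k)$.
By (C5), $Z(\R^2/\Gamma)$ is the right-hand trace in Theorem \ref{thm:A}.
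Theorem \ref{theo:RG} thus gives the convergence of the traces and Theorem \ref{thm:B}.

For the eigenvalues, take $\alpha=0$.
Let $\mu_N$ be the counting measure of the spectrum of $NH_N/2\pi$, and $\mu$ that of $D-c/12$.
The finite measures $e^{-2\pi x}\mu_N(dx)$ have two-sided Laplace transforms that converge, on a dense subset of a neighbourhood of $0$, to that of $e^{-2\pi x}\mu(dx)$.
Hence they converge weakly.
As these are weighted counting measures and $\mu$ is discrete, the ordered eigenvalues converge with their multiplicities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Fix $m$.
Fourier inversion in $\alpha\in2^{-m}\Z/\Z$ gives the convergence of the traces on each eigenspace of $R_N^{N/2^m}$ separately.
So the ordered eigenvalues converge in each of these eigenspaces.
Choose a joint orthonormal eigenbasis of $D$ and $P$.
For $N$ large, we can send its first $m$ vectors to orthonormal joint eigenvectors of $NH_N$ and $R_N^{N/2^m}$, so that the rotation eigenvalues agree and the energies agree up to $1/m$.
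Let $\iota_N$ be this map, extended by zero, with $m=m(N)$ tending slowly to infinity.
The claims hold on each basis vector, hence on $\cH$ by boundedness.
\end{proof}

\end{document}
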